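\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\om{\omega}\def\ol{\overline}\def\pa{\partial}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cF{\mathcal F}\def\cR{\mathcal R}
\def\fa{\mathfrak a}\def\fc{\mathfrak c}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\Res{\operatorname{Res}}

\begin{document}
\title{The spinorial Yamabe problem on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g,\sigma)$ be a compact Riemannian surface with an arbitrary spin
structure. We show that $[g]$ contains a smooth metric whose Dirac operator has
an eigenspinor of constant length with positive eigenvalue. Equivalently, the
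equation $D\Psi=|\Psi|^2\Psi$ has a solution without zeros. No strict Aubin-type
inequality is assumed, and harmonic spinors are allowed. In genus at least $2$ we
obtain infinitely many such metrics, whose area measures approximate the flat
measure of any given holomorphic $1$-form. Hence every pair of a conformal type
and a spin structure is realized by an unbranched periodic surface of constant
mean curvature in $\R^3$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M,g,\sigma)$ be a closed connected Riemannian spin manifold of dimension
$n\geq2$, and let $\lambda^+_{\min}(M,g,\sigma)$ be the infimum of the first
positive Dirac eigenvalue over the metrics of volume $1$ in $[g]$. Ammann,
Grosjean, Humbert and Morel \cite{AGHM} proved the Aubin-type inequality
\begin{equation}\label{aubin}
\lambda^+_{\min}(M,g,\sigma)\leq\lambda^+_{\min}(\mathbb S^n).
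\end{equation}
When it is strict, Ammann \cite{Am} showed that the infimum is attained by a
possibly degenerate metric $|\Psi|^{4/(n-1)}g$, where
\begin{equation}\label{yamabe}
D\Psi=\lambda|\Psi|^{2/(n-1)}\Psi,\qquad\lambda>0.
\end{equation}
A solution of \eqref{yamabe} without zeros amounts to a Riemannian metric in
$[g]$ with an eigenspinor of constant length. To find such a metric for given
$[g]$ and $\sigma$ is the spinorial counterpart of the Yamabe problem. We solve
this problem for $n=2$. Round spheres and flat tori are solutions, so only the
following case has to be treated.

\begin{thm}\label{main}
Let $(M,g,\sigma)$ be a closed spin surface of genus $\gamma\geq2$, and let
$\om_0$ be a holomorphic $1$-form with $\int_M\frac i2\om_0\wedge\bar\om_0=1$.
Then there are smooth metrics $g_j\in[g]$ of area $1$ and spinors $\Psi_j$ on
$(M,g_j,\sigma)$ such that
$$D\Psi_j=\lambda_j\Psi_j,\qquad|\Psi_j|\equiv1,\qquad\lambda_j\to+\infty,$$
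and such that $dv_{g_j}$ converges weakly to $\frac i2\om_0\wedge\bar\om_0$.
\end{thm}

The proof constructs the Gauss map of $\Psi_j$, which is a harmonic map to
$\mathbb S^2$. We cut $M$ along many level circles of a circle-valued harmonic
function. Near these circles the map covers the sphere many times, alternately
almost holomorphically and almost antiholomorphically. In the limit, the matching
conditions reduce to an equation in the Jacobian of $M$, which can be solved on
every Riemann surface. The spin structure cannot be read off from the homotopy
class of the Gauss map. We prescribe it by choosing a lift of this equation to the
universal cover of the Jacobian. One exponentially small obstruction remains,
and we compute it by the saddle point method.

The theorem of \cite{Am} needs strictness in \eqref{aubin} and allows up to
$\gamma-1$ zeros. The mass endomorphism, which gives a criterion for strictness,
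vanishes on surfaces \cite{AHM}. The analogous problem for higher eigenvalues is
studied in \cite{KMP,Ma}. Solutions of \eqref{yamabe} \emph{with} zeros arise from
meromorphic functions whose differential is the square of a spinor (for such
functions see \cite{AP}), so the absence of zeros is the essential point. It forces
the Gauss map to be non-holomorphic of degree $\pm(\gamma-1)$, the extreme value
allowed by Eells and Wood \cite{EW}. Lemaire \cite{Le} constructed such maps on
particular Riemann surfaces, and further examples come from the known periodic
surfaces of constant mean curvature, starting with Lawson's \cite{La}.

Our building blocks are perturbations of multiply covered Delaunay surfaces with
small necks. The scheme of gluing modulo finitely many obstructions and removing
them by balancing is due to Kapouleas \cite{Ka}; see \cite{MP} for the matching of
boundary data and \cite{KKS} for conservation laws. In those constructions the
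conformal type is not prescribed. The bilinear form of Section~\ref{decomp} was
introduced by Forni \cite{Fo} in Teichm\"uller dynamics.

A spinor of constant length with $D\Psi=\lambda\Psi$ defines an isometric
immersion of the universal cover $\widetilde M$ into $\R^3$ with constant mean
curvature $\lambda$ and with translational periods \cite{Fr,Am}. It also makes the
metric conformally critical for the normalized eigenvalue
$\lambda_k\operatorname{Area}^{1/2}$, where $k$ is the largest index with
$\lambda_k=\lambda$ \cite{KMP}. This gives the following consequence.

\begin{cor}
Let $M$ be a compact Riemann surface of genus at least $2$ with a spin structure
$\sigma$. There are infinitely many non-congruent unbranched conformal immersions
$\widetilde M\to\R^3$ of mean curvature $1$, with translational periods, which
induce $\sigma$. The conformal class contains infinitely many smooth metrics of
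area $1$ which are conformally critical for a Dirac eigenvalue.
\end{cor}

Our metrics do not minimize the first eigenvalue. The method uses complex
analysis and gives no result for $n\geq3$.

Section~\ref{harm} translates the problem into one about harmonic maps.
In Section~\ref{decomp} we choose the decomposition of $M$, and in
Section~\ref{limit} we solve the limit problem. Section~\ref{local} contains the
local solutions and their matching. The obstructions are computed in
Section~\ref{periods} and removed in Section~\ref{proof}.

\section{A formulation in terms of harmonic maps}\label{harm}

A spin structure is a square root $\Sigma$ of the canonical bundle $K$, and
spinors are sections of $\Sigma\oplus\ol\Sigma$. Write
$\Psi=(\psi_1\sqrt{dz},\ol{\psi_2\sqrt{dz}})$, $\psi=(\psi_1,\psi_2)$ and
$J\psi=(\bar\psi_2,-\bar\psi_1)$. For the metric $e^{2\varphi}|dz|^2$ we have
$|\Psi|^2=e^{-\varphi}|\psi|^2$, and $D\Psi=\lambda\Psi$ reads
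$\psi_{\bar z}=\frac\lambda2e^\varphi J\psi$. The sign convention is irrelevant,
as the spectrum is symmetric.

For a map $f$ to $\mathbb S^2=\C\cup\{\infty\}$ we set
$$W_f=\frac{\ol{f_{\bar z}}\,dz}{(1+|f|^2)^2},\qquad
\Theta_f=(\Theta^0_f,\Theta^1_f,\Theta^2_f)=(1,f,f^2)W_f,\qquad
\cH_f=\pa f\;W_f .$$
In a coordinate we identify differentials with their coefficients. Both $\Theta_f$
and the Hopf differential $\cH_f$ are smooth across the poles of $f$. The latter is
invariant under rotations and under the antipodal map $\fa f=-1/\bar f$. The map $f$
is harmonic if
\begin{equation}\label{hm}
f_{z\bar z}=\frac{2\bar f f_zf_{\bar z}}{1+|f|^2},\qquad\text{equivalently}\qquad
(W_f)_{\bar z}=-2\bar f(1+|f|^2)|W_f|^2 .
\end{equation}
In this case $\cH_f$ is holomorphic.

\begin{lem}\label{spinor}
Let $w$ be a holomorphic $1$-form and let $\psi$ be a nowhere vanishing solution of
\begin{equation}\label{sys}
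\bar\pa\psi=|\psi|^2J\psi\;\bar w .
\end{equation}
Then $f=\psi_1/\psi_2$ is harmonic, and
$$\Theta_f=(\psi_2^2,\psi_1\psi_2,\psi_1^2)\,w,\qquad
\cH_f=w\,(\psi_2\pa\psi_1-\psi_1\pa\psi_2).$$
Conversely, if $f$ is harmonic and $\Theta_f=(\psi_2^2,\psi_1\psi_2,\psi_1^2)\,dz$
with $\psi$ smooth and nowhere zero, then \eqref{sys} holds with $w=dz$.
\end{lem}

\begin{proof}
By $\mathrm{SU}(2)$-invariance we may assume $\psi_2\neq0$. Equation \eqref{sys}
gives $f_{\bar z}=|\psi|^4\bar w/\psi_2^2$, that is, $W_f=\psi_2^2w$. Its second
component then gives \eqref{hm}. For $w=dz$ these steps can be reversed.
\end{proof}

Let $\phi:M\to\mathbb S^2$ be harmonic with $\Theta_\phi$ nowhere zero. The local
pairs $\psi\sqrt{dz}$ are determined up to sign. They define a spin structure
$\sigma_\phi$ and a spinor $\Psi$. For the smooth metric
\begin{equation}\label{metric}
g_\phi=|\psi|^4|dz|^2=\frac{|\phi_{\bar z}|^2}{(1+|\phi|^2)^2}\,|dz|^2
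\end{equation}
we have $|\Psi|=1$ and $D\Psi=2\Psi$. Thus we have to find such maps with
$\sigma_\phi=\sigma$.

\begin{lem}\label{noether}
{\rm(a)} If $f$ is harmonic, then $\Re\Theta^1_f$ and $\Theta^0_f-\ol{\Theta^2_f}$
are closed.

{\rm(b)} Let $f$ and $\tilde f$ be $\C$-valued $C^1$ maps on the two closed sides
of a segment $\Re z=\mathrm{const}$, which agree on the segment. Then, on the segment,
\begin{equation}\label{jumpW}
\cH_{\tilde f}-\cH_f=\tilde f_z\,(W_{\tilde f}-W_f)
+\ol{f_{\bar z}}\;\ol{(W_{\tilde f}-W_f)} .
\end{equation}
If $\cH_{\tilde f}=\cH_f$ and $|\tilde f_z|>|f_{\bar z}|$ there, the two maps form a
$C^1$ map. It is smooth and harmonic if both are harmonic.
\end{lem}

\begin{proof}
Part (a) follows from $(\Theta_f)_{\bar z}=(-2\bar f,1-|f|^2,2f)(1+|f|^2)|W_f|^2$.
In (b) the tangential derivatives agree, so
$\tilde f_z-f_z=\tilde f_{\bar z}-f_{\bar z}$. This gives \eqref{jumpW} and the
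$C^1$ matching. A $C^1$ weak solution of \eqref{hm} is smooth.
\end{proof}

\section{The decomposition of the surface}\label{decomp}

\subsection{Generic holomorphic forms}
Let $\Omega$ be the space of holomorphic $1$-forms, with
$\|\om\|^2=\int\frac i2\om\wedge\bar\om$. Let $\Omega^\circ$ be the connected open
set of forms with simple zeros $p_1,\dots,p_m$, where $m=2\gamma-2$. For
$\om\in\Omega^\circ$ we define symmetric bilinear forms on $\Omega$ by
$$r_i(\nu,\nu')=\Res_{p_i}\frac{\nu\nu'}{\om},\qquad
B_\om(\nu,\nu')=\frac12\int_M\bar\om\wedge\frac{\nu\nu'}{\om}.$$
If $\om$ moves in the direction $\nu'$, then
\begin{equation}\label{move}
\nu(\dot p_i)=-r_i(\nu,\nu').
\end{equation}
Locally on $\Omega^\circ$ we put $\tau_i(\om)=\int_o^{p_i}\om$, where $o$ is a base point.

If $M$ is not hyperelliptic, let $\cR\subset\C^m$ consist of the constant vectors.
If $M$ is hyperelliptic with involution $\iota$, we take $o$ fixed by $\iota$,
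number the zeros so that $p_{i+\gamma-1}=\iota p_i$ for $i<\gamma$, and let
$\cR=\{n:n_{i+\gamma-1}=n_i\}$. We have $\sum n_ir_i=0$ for $n\in\cR$, by the residue
theorem in the first case and because $\iota^*=-1$ on $\Omega$ in the second.

\begin{lem}\label{relations}
Let $0\neq\nu\in\Omega$ and $n\in\C^m$. If $\sum n_i\,p_i^*\nu$ vanishes on a
nonempty open subset of $\Omega^\circ$, then $n\in\cR$.
\end{lem}

\begin{proof}
The vectors with this property form a linear space. It contains $\cR$ by
\eqref{move}, and it is not $\C^m$ because $p_1$ is not constant. If $M$ is not
hyperelliptic, the monodromy group of the hyperplane sections of the canonical curve
is the full symmetric group \cite[Chapter III, \S1]{ACGH}. Our space is invariant
under this group, hence equals $\cR$. In the hyperelliptic case the form is
$\sum_{i<\gamma}(n_i-n_{i+\gamma-1})p_i^*\nu$, and $p_1,\dots,p_{\gamma-1}$ vary
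independently.
\end{proof}

\begin{lem}\label{forni}
The form $B_\om$ is nondegenerate for $\om$ in a dense open subset of $\Omega^\circ$.
\end{lem}

\begin{proof}
Fix $\om_1\in\Omega^\circ$. Near $\om_1$, Riemann's bilinear relations give
$B_\om=\mathcal B(\om,\om)$, where
$$\mathcal B(\om,\om')=\mathcal B_0(\om,\om')-\pi i\sum_j\ol{\tau_j(\om')}\,r_j .$$
Here the $r_j$ belong to $\om$, and $\mathcal B_0$ is a sum of products of periods of
$\ol{\om'}$ and of $\nu\nu'/\om$. In particular $\det B_\om$ is real analytic. Suppose
that it vanishes identically. Since $\det\mathcal B$ is holomorphic in $\om$ and
antiholomorphic in $\om'$, it vanishes identically too.

Put $\om=\om_1$ and continue this identity in $\om'$ along a loop in $\Omega^\circ$,
based at $\om_1$, along which each zero $p_j$ describes a closed curve. Then
$\tau_j$ changes by the period of $\om_1$ over this curve. These period vectors form
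a subgroup $\mathcal G\subset\C^m$. The polynomial
$$n\mapsto\det\Big(B_{\om_1}-\pi i\sum n_jr_j\Big)$$
vanishes on the conjugate of $\mathcal G$, hence on its complex span.

If $n$ annihilates $\mathcal G$, then $\sum n_jp_j^*\om_1$ is exact on the connected
finite cover of $\Omega^\circ$ on which the zeros are numbered. Over a complex affine
line this cover consists of punctured compact Riemann surfaces, and the $p_j$ extend
holomorphically over the punctures. So the form vanishes, and $n\in\cR$ by
Lemma~\ref{relations}. Hence our polynomial vanishes on $\cR^\perp$. Being invariant
under translation by $\cR$, it vanishes on $\C^m$.

Each $r_j$ is the square of a linear form, and these linear forms have the common
kernel $\C\om_1$. Let $I$ index $\gamma-1$ independent ones. The coefficient of
$T^{\gamma-1}$ in $\det(B_{\om_1}+T\sum_Ir_j)$ is a nonzero multiple of
$B_{\om_1}(\om_1,\om_1)\neq0$, a contradiction.
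\end{proof}

We call $\om_0\in\Omega^\circ$ \emph{generic} if $B_{\om_0}$ is nondegenerate, if
$\sum n_ir_i\neq0$ for all $n\in\Z^m\setminus\cR$, and if $\Re\om_0$ has nonzero
period on every nonzero class in $H_1(M;\Z)$. Generic forms are dense, by the two
lemmas and Baire's theorem. By a diagonal argument it suffices to prove
Theorem~\ref{main} for generic $\om_0$, which we now fix.

\subsection{The position of the critical values}
If the periods of $\Re\om$ lie in $2\Z$, we write $\om=dx+i\,dy$ with
$x:M\to\R/2\Z$ and $y$ multivalued. Suppose that the values $x(p_i)$ are distinct.
As $x$ increases through $x(p_i)$, either two level curves merge into one, or one
splits into two. We call $p_i$ \emph{merging} or \emph{splitting} accordingly.
There are $\gamma-1$ zeros of each kind.

\begin{prop}\label{choice}
There is a sequence of such forms $\om$, with $t:=\|\om\|\to\infty$ and
$\om/t\to\om_0$, and of primitives $x$, with the following properties.
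\begin{enumerate}
\item[\rm(i)] The critical values are distinct. For some $\delta\geq1/(40\gamma)$,
those of the merging zeros lie in $[\delta,\frac1{10}]$, those of the splitting zeros
lie in $[-\frac1{10},-\delta]$, and both $\pm\delta$ occur.
\item[\rm(ii)] Every maximal cylinder of regular level curves has height greater than $4$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\varepsilon=1/(20\gamma)$. We regard $(x(p_i))_i$ as a point of a torus
$\mathbb T$. If $M$ is not hyperelliptic, $\mathbb T$ is $(\R/2\Z)^m$ modulo the
diagonal. Otherwise we normalize $x(o)=0$, and $\mathbb T$ is the subtorus
$\xi_{i+\gamma-1}=-\xi_i$. The nontrivial characters of $\mathbb T$ are given by
vectors $n\in\Z^m\setminus\cR$.

There is a finite set $\mathcal N$ of nontrivial characters such that every closed
subgroup on which no element of $\mathcal N$ is trivial meets every open ball of
radius $\varepsilon/4$ for the maximum norm. To see this, take a trigonometric
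polynomial with positive mean which is negative outside such a ball, and average its
translates over the subgroup. We include the differences of two coordinates in $\mathcal N$.

Let $L\subset\Omega$ be the lattice of forms whose real periods lie in $2\Z$. By
\eqref{move}, the function $\tau_n=\Re\sum n_i\tau_i$ has Hessian $-\Re\sum n_ir_i$,
which is homogeneous of degree $-1$. Choose $\nu\in L$ on which none of the Hessians
at $\om_0$, $n\in\mathcal N$, vanishes. Let $\om'\in L$ be large with direction close
to $\om_0$. On $0\leq j\leq2|\mathcal N|$, the second derivative of
$j\mapsto\tau_n(\om'+j\nu)$ is nonzero and arbitrarily small. So this function lies in
$2\Z$ for at most two integers $j$: three would give a small nonzero second divided
difference which is rational with bounded denominator. Hence some $\om''=\om'+j\nu$
satisfies $\tau_n(\om'')\notin2\Z$ for all $n\in\mathcal N$.

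The critical values of $\om''$ are distinct, and passing to a positive multiple does
not change the kind of a zero. For arbitrarily large integer multiples $\om$ of $\om''$,
the critical values are within $\varepsilon/4$ of
$\varepsilon,\dots,(\gamma-1)\varepsilon$ at the merging zeros and of
$-\varepsilon,\dots,-(\gamma-1)\varepsilon$ at the splitting zeros. In the
hyperelliptic case this target can be taken in $\mathbb T$, because $\iota$ exchanges
the two kinds. Adding a constant of modulus at most $\varepsilon/4$ to $x$ gives (i).
A large multiple gives (ii).
\end{proof}

The components of $\{x\in\Z\}$ will be called \emph{circles}. They are even or odd.
All level curves are oriented by $dy$, and ``right'' means the side of increasing $x$.
We write $\oint_c\om=i\ell_c$. The circles cut $M$ into \emph{cells}, and $l(c)$,
$r(c)$ denote the cells to the left and right of $c$.

On a cell we subtract an integer from $x$ so that $0\leq x\leq1$. The cell consists of
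three \emph{pieces}: the \emph{left collar} $x\leq\frac14$, the \emph{neck}
$\frac14\leq x\leq\frac34$, and the \emph{right collar} $x\geq\frac34$. A collar is
even or odd like its circles. Each cell contains at most one zero. A merging zero lies
in an even left collar, and a splitting zero in an even right collar. Such a collar is
a pair of pants. We call its two circles the \emph{legs} of the zero; by (ii) they lead
to two different cells. All other pieces are flat cylinders.

\section{The limit problem}\label{limit}

We use Serre duality in the following form. Prescribe a smooth $(0,1)$-form
$\vartheta$, jumps of class $H^{5/2}$ on finitely many regular level curves, and
simple polar parts at finitely many other points. A function $\chi$ with these jumps
$\chi^r-\chi^l$ and poles, and with $\bar\pa\chi=\vartheta$ elsewhere, exists if and only if
\begin{equation}\label{serre}
\int_M\vartheta\wedge\nu+\int(\chi^r-\chi^l)\,\nu+2\pi i\sum\Res(\chi\nu)=0
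\qquad\text{for all }\nu\in\Omega.
\end{equation}
It is unique up to a constant and of class $H^3$ up to the curves.

\subsection{An equation in the Jacobian}
Fix signs $\epsilon_i=\pm1$ with sum $0$, and an integral $1$-chain $\fc_0$ with
boundary $\sum\epsilon_ip_i(\om_0)$. Define $\zeta_0\in\Omega$ by
$B_{\om_0}(\zeta_0,\nu)=2\pi i\int_{\fc_0}\nu$ for all $\nu$. Adding elements of
$2H_1(M;\Z)$ to $\fc_0$ moves $\zeta_0$ by a full lattice. We may therefore assume that
$\zeta_0$ vanishes at no zero of $\om_0$. Let $\Gamma=\{x\in\frac14+\Z\}$ be the union
of the left ends of the necks.

\begin{prop}\label{abel}
For large $t$ there is $\eta\in\Omega^\circ$, with $\eta-\om\to\zeta_0$, whose zeros
$z_i\neq p_i$ lie in the interior of the same collars as the $p_i$, and there is a
meromorphic function $A_*$ on $M$ cut along $\Gamma$ with
$$\operatorname{div}A_*=\sum\epsilon_iz_i,\qquad
A_*^r=\frac\eta\om\,A_*^l\quad\text{on }\Gamma.$$
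Moreover the bilinear form
\begin{equation}\label{nondeg}
(\dot\eta,\nu)\mapsto\int_\Gamma\frac{\dot\eta\,\nu}{\eta}
+2\pi i\sum\epsilon_i\Res_{z_i}\frac{\dot\eta\,\nu}{\eta}
\end{equation}
is nondegenerate on $\Omega$.
\end{prop}

\begin{proof}
Let $\eta=\om+\zeta$ with $\zeta$ bounded. Near $p_i$ we use a coordinate $\xi$ with
$\om=t\,d(\xi^2)$. Then $\xi(z_i)=O(1/t)$, so $z_i$ lies in the collar of $p_i$. In this
chart $\Gamma$ consists of $O(t)$ arcs of hyperbolas, on which $|\xi|\geq C^{-1}t^{-1/2}$.
On each arc $\int|\xi|^{-2}|d\xi|=O(t^{1/2})$. Outside these charts $\Gamma$ has length
$O(t)$ for a fixed metric, and $\zeta/\om=O(1/t)$. Hence
$$\sup_\Gamma|\zeta/\om|=O(t^{-1/2}),\qquad\int_\Gamma|\zeta/\om|^2|\nu|=O(t^{-1/2}).$$
Extend $\fc_0$ by short arcs to a chain $\fc$ with boundary $\sum\epsilon_iz_i$. Using the
principal logarithm, put
$$\Phi(\eta)\nu=\int_\Gamma\log(\eta/\om)\,\nu-2\pi i\int_\fc\nu .$$
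The integrals of $\zeta\nu/\om$ over the sets $\{x\in s+\Z\}$, $0\leq s\leq1$, differ
from each other by residues of size $O(1/t)$. Their mean is
$\int_Mdx\wedge\zeta\nu/\om=B_\om(\zeta,\nu)$. Therefore
$\Phi(\om+\zeta)\to B_{\om_0}(\zeta-\zeta_0,\cdot)$ locally uniformly in $\zeta$. As
$\Phi$ is holomorphic, it has a zero $\eta$ with $\eta-\om\to\zeta_0$ and with invertible
derivative. By \eqref{move} this derivative is \eqref{nondeg}. Since $\eta(p_i)\neq0$, we
have $z_i\neq p_i$.

By \cite[Lemma 20.5]{Fs} there is a function $A_0$ which is locally a smooth nowhere
vanishing multiple of a meromorphic function with divisor $\pa\fc$, and which satisfies
\begin{equation}\label{weak}
\int_M\frac{dA_0}{A_0}\wedge\nu=2\pi i\int_\fc\nu
\end{equation}
for all smooth closed $1$-forms $\nu$. We put $A_*=A_0e^\chi$, where
$\bar\pa\chi=-\bar\pa A_0/A_0$ and $\chi$ jumps by $\log(\eta/\om)$ on $\Gamma$.
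Condition \eqref{serre} is exactly $\Phi(\eta)=0$.
\end{proof}

\subsection{A discrete Laplacian}
Write $\oint_c\eta=ie_c$. For a complex function $b$ on the set of cells put
$d_c=b_{r(c)}-b_{l(c)}$ and
$$(\cL b)_X=\sum_{r(c)=X}e_cd_c-\sum_{l(c)=X}\bar e_cd_c,\qquad
\langle b,b'\rangle=\sum_Xb_X\ol{b'_X}.$$

\begin{lem}\label{laplace}
For large $t$ the operator $\cL$ is Hermitian and nonnegative, and its kernel consists
of the constants.
\end{lem}

\begin{proof}
Represent a basis of $H^1(M;\R)$ by forms vanishing near the zeros of $\om_0$. This shows
$\|[c]\|\leq C\ell_c/t$ for a fixed norm on homology, and hence
$|e_c-\ell_c|\leq C\ell_c/t$. We have $[c]\neq0$ and $\oint_c\Re\om=0$, so
$\min_c\|[c]\|\to\infty$ because $\om_0$ is generic. Since $\sum\ell_c=t^2$, the number
$N$ of circles is $o(t)$.

Consider the connected graph whose vertices are the cells and whose edges are the circles.
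By Stokes' theorem $(e_c)$ is a cycle of this graph. It follows that
$$\langle\cL b,b\rangle=\sum_c\Re e_c\,|d_c|^2-2\sum_c\Im e_c\,\Im(b_{r(c)}\bar b_{l(c)}).$$
This is real, so $\cL$ is Hermitian. Decompose the real cycle $(\Im e_c)$, without
cancellation, into multiples of simple closed paths. The sum of
$\pm\Im(b_{r(c)}\bar b_{l(c)})$ along such a path is unchanged by adding a constant to $b$.
Its modulus is therefore at most $(\sum|d_c|)^2\leq N\sum|d_c|^2$, summed over the path.
So the last term above is bounded by $2N\sum|\Im e_c||d_c|^2=o(1)\sum\ell_c|d_c|^2$.
\end{proof}

From now on $\om$ is fixed, with $t$ large.

\subsection{Nondegeneracy}
Fix an even circle $c_0$ and put $\ell_0=\ell_{c_0}$. Since $H^1(M,K^2)=0$, every smooth
jump along $c_0$ is realized by a holomorphic quadratic differential on $M$ cut along
$c_0$, with the usual Sobolev estimates. Let $\mathcal Q$ be the space of those $q$ for which
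$$q^r-q^l=\mu\,\om^2\quad\text{with a constant }\mu=\mu(q).$$
It has dimension $3\gamma-2$. We consider the Hilbert space of all $U=(q,a,w,P,Q)$, where
$q\in\mathcal Q$, where $a\in H^3$ is a holomorphic function and $w\in H^2$ a holomorphic
$1$-form on each collar, and where $P,Q\in H^2$ are holomorphic functions on each neck.
We put $(a_1,a_2)=(1,a)$ on the collars containing a pole of $A_*$, and $(a_1,a_2)=(a,1)$
on the others. Let $A=a_1/a_2$, and fix an interior point $o'$ of a collar without zeros.
The \emph{limit problem} $\cF(U)=0$ is
\begin{align}
aw\om-q&=0&&\text{on the collars,}\label{L1}\\
PQ\om^2-q&=0&&\text{on the necks,}\label{L2}\\
A^r-A^l&=0&&\text{on the circles,}\label{L3}\\
A-P=0,\quad A^{-1}-Q&=0&&\text{on the right, resp.\ left, ends of the necks,}\label{L4}\\
A(o')-A_*(o')&=0.\label{L5}
\end{align}
The first two expressions are holomorphic of class $H^2$, and the third lies in $H^{5/2}$.
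For \eqref{L4} we use the space $Y$ which is the sum of $H^{5/2}$ and of the traces of
holomorphic $H^2$ functions on the neck. At a right end this means that the Fourier modes
$e^{i\xi y}$ are measured in $H^{3/2}$ for $\xi\geq0$ and in $H^{5/2}$ for $\xi<0$. At a
left end the signs are reversed.

A solution $U_*$ is given by
$$q=\om\eta,\qquad A=A_*,\qquad w=\eta/a,\qquad P=A_*,\qquad Q=\eta/(\om A_*).$$
Here $w$, $P$ and $Q$ have no zeros. The map $\cF$ is smooth near $U_*$.

\begin{prop}\label{iso}
The derivative $D\cF(U_*)$ is an isomorphism.
\end{prop}

\begin{proof}
If $q\in\mathcal Q$ vanishes at all $p_i$, Stokes' theorem for $q/\om$ gives $\mu=0$, so
$q\in\om\Omega$. By counting dimensions, evaluation at the $p_i$ maps $\mathcal Q$ onto $\C^m$.

We solve the linearized system with given right-hand sides. Equation \eqref{L1} prescribes
the values $\dot q(p_i)$. Thus $\dot q=q_1+\om\dot\eta$, with $q_1$ known and
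$\dot\eta\in\Omega$ free. Put $\chi=\dot A/A$ on the collars and $\chi=\dot P/P$ on the
necks. Then \eqref{L1} determines $\dot w$, which is holomorphic if and only if
$$\Res_{z_i}(\chi\nu)=\epsilon_i\Res_{z_i}(\dot\eta\,\nu/\eta)+\text{known terms}.$$
Equation \eqref{L2} determines $\dot Q$. Equations \eqref{L3} and \eqref{L4} prescribe the
jumps of $\chi$: they are known terms, plus $\dot\eta/\eta$ on $\Gamma$. On the ends of the
necks the known terms lie in $Y$. After subtracting holomorphic $H^2$ functions on the
necks, all jumps lie in $H^{5/2}$. Since \eqref{nondeg} is nondegenerate, \eqref{serre}
holds for exactly one $\dot\eta$. Finally \eqref{L5} fixes the constant in $\chi$.
\end{proof}

\section{The local solutions}\label{local}

\subsection{The parameters}
By Dirichlet's approximation theorem there is a sequence $k\to\infty$ along which
$\exp(ik\oint dy)\to1$ for every closed curve. Passing to a subsequence, we assume that
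each $e^{iky(p_i)}$ converges. Put
$$\theta=k^{-1/2}e^{-k\delta}.$$
The parameters are a real number $s$, a function $b$ on the cells with sum $0$, and
$\rho\in\C$, subject to
\begin{equation}\label{range}
|s|\leq s_0,\qquad|(b,\rho)|\leq C_0\theta .
\end{equation}
The constants $s_0$ and $C_0$ will be chosen independently of $k$. All estimates refer to
$k\to\infty$, and are uniform in \eqref{range} and for $U$ in a small ball around $U_*$.
We write $O^*(e^{-ck})$ for a bound $Ck^Ce^{-ck}$. Since $\delta\leq\frac1{10}$, we have
$O^*(e^{-k/4})=o(\theta^2)$. To a cell $X$ we attach the rotation
$$R_X=\begin{pmatrix}\sqrt{1-|b_X|^2}&b_X\\-\bar b_X&\sqrt{1-|b_X|^2}\end{pmatrix}.$$

On each piece let $z=x+iy$, with $0\leq x\leq1$ and a branch of $y$. The monodromy of
$e^{kz}$ tends to $1$. As the piece is planar, there are holomorphic forms
$\vartheta_k\to0$ near it such that $\exp(s+kz+\int\vartheta_k)$ is single valued. On a
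neck we take for $\vartheta_k$ a real multiple of $dz$. We denote this function by $E$ on a
left collar, by $e^kE$ on a right collar, and by $E_-=e^kE_+$ on a neck. Thus
$E_\pm=\mathrm{const}\cdot e^{k'z}$ with $k'-k\to0$. The quotients $E^r/E^l$ on circles,
$E/E_+$ on right ends and $E/E_-$ on left ends tend to $1$ in $C^\infty$.

Choose a holomorphic quadratic differential $q'=O^*(1)$ on $M$ cut along $c_0$, with jump
$E^lA_*\om^2$, which depends on $s$ only through the factor $e^s$. Put $\tilde q=q+\rho q'$.

\subsection{The collars}
Let $(E_1,E_2)$ be $(E,1)$ on a right collar and $(1,1/E)$ on a left collar. The moduli of
$E_1$, $E_2$ and $E_1E_2$ lie between $C^{-1}e^{-k/4}$ and $C$. We solve \eqref{sys} with the form
$$\tilde w=\frac{ke^{-k}}{E_1E_2}\,w,\qquad\text{setting}\qquad\psi=(E_1a_1,E_2a_2)+h .$$
Let $\mathcal T:H^2\to H^3$ be a bounded right inverse of $\bar\pa$ on the collar. Since
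$\tilde w=O^*(e^{-3k/4})$ in the algebra $H^2$, the map
$h\mapsto\mathcal T(|\psi|^2J\psi\,\ol{\tilde w})$ is a contraction of the unit ball of
$H^3$. Its fixed point is $O^*(e^{-3k/4})$. Hence $\psi_i=E_i(a_i+O^*(e^{-k/2}))$ in $H^3$,
and $\psi$ has no zeros. By Lemma~\ref{spinor}, $f=\psi_1/\psi_2$ is harmonic, and
\begin{align}
k^{-2}e^k\cH_f&=aw\om+o(1)&&\text{in }H^2,\label{C1}\\
k^{-1}e^k\Theta_f&=(a_2^2/E,\;a,\;Ea_1^2)\,w+O^*(e^{-k/2})&&\text{uniformly,}\label{C2}\\
f/E&=A+O^*(e^{-k/2})&&\text{in $H^3$ away from the $z_i$.}\label{C3}
\end{align}

\subsection{The necks}
Put $\alpha=kE_+P$ and $\beta=kQ/E_-$. Their means $\alpha_0$, $\beta_0$ over a level curve
do not depend on the curve, so they are $O^*(e^{-3k/4})$. Let $F$ and $G$ be the holomorphic
primitives of $\alpha-\alpha_0$ and $\beta-\beta_0$ with mean $0$. We solve \eqref{hm} by
$$v=F+\bar G+(\alpha_0+\bar\beta_0)\,x+h,\qquad h=0\text{ on the boundary.}$$
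For $\|h\|_{H^3}\leq e^{-k}$ we have $v=O^*(e^{-k/4})$ in $H^3$ and
$v_zv_{\bar z}=O^*(e^{-k})$ in $H^2$. So the right-hand side of \eqref{hm} is
$O^*(e^{-5k/4})$, with Lipschitz constant $O^*(e^{-k/2})$ in $h$. The contraction principle
gives a unique solution in this ball, and $h=O^*(e^{-5k/4})$ in $H^3$. It follows that
\begin{equation}\label{N1}
Z:=k^{-2}e^k\,\frac{(\alpha+h_z)(\beta+\ol{h_{\bar z}})}{(1+|v|^2)^2}
=PQ+O^*(e^{-k/2})\quad\text{in }H^2.
\end{equation}
For the cell $X$ of the neck we define
$$\kappa_X=k^{-1}e^k\Big(\oint\alpha\,dz+\ol{\oint\beta\,dz}\Big).$$
If $\kappa_X=0$, then $\alpha_0=\bar\beta_0$. In this case $v_z=\alpha+h_z$ and
$\ol{v_{\bar z}}=\beta+\ol{h_{\bar z}}$, so $Z\om^2=k^{-2}e^k\cH_v$ is holomorphic.

\subsection{The matching conditions}
Let $\mathcal P$ be the orthogonal projection of $H^2$ onto the holomorphic functions on the
neck. Let $\Lambda_\pm$ be the Fourier multiplier with symbol $(k'+|\xi|)/k$ for
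$\pm\xi\geq0$ and $1$ otherwise. It is injective and uniformly bounded from $H^{5/2}$ to $Y$.
The system $\cF_k(U;b,\rho,s)=0$ consists of \eqref{L5} and
\begin{gather*}
k^{-2}e^k\cH_f-\tilde q=0,\qquad(\mathcal PZ)\om^2-\tilde q=0,\qquad
(f^r-R_{r(c)}R_{l(c)}^{-1}f^l)/E^l=0,\\
\Lambda_+\big((f-v)/E_+\big)=0,\qquad\Lambda_-\big((1/f+\bar v)E_-\big)=0,
\end{gather*}
in place of \eqref{L1}--\eqref{L4}.

\begin{lem}\label{close}
We have $\cF_k=\cF+o(1)$ uniformly. For fixed $k$, the maps $\cF_k$ and $\kappa$ are
sequentially continuous in $(U,b,\rho,s)$ for the weak topologies.
\end{lem}

\begin{proof}
For the first three equations we use \eqref{C1}, \eqref{N1}, \eqref{C3} and the fact that
$\theta$ is exponentially small. On a right end we have $f/E_+=A+o(1)$ and
$G=O^*(e^{-3k/4})$ in $H^{5/2}$. If $P_\xi$ are the Fourier coefficients of $P$ on this
curve, then
$$\frac v{E_+}=\sum_{\xi\neq-k'}\frac{k}{k'+\xi}\,P_\xi e^{i\xi y}+O^*(e^{-k/2})
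\quad\text{in }H^{5/2}.$$
Up to $o(1)$ in $Y$, the difference $\Lambda_+((f-v)/E_+)-(A-P)$ thus has the coefficients
$$\Big(\frac{k'+\xi}k-1\Big)A_\xi\quad(\xi\geq0),\qquad
\Big(1-\frac k{k'+\xi}\Big)P_\xi\quad(\xi<0),$$
where the last fraction is omitted for $\xi=-k'$. Now $A$ is bounded and holomorphic on a
fixed strip to the right of the curve, and so is $P$ to the left. Hence the coefficients
$A_\xi$, $P_\xi$ which occur here decay exponentially. Their factors are $O((1+|\xi|)/k)$ for
$\xi\geq-k/2$, and $O(k)$ otherwise. So the difference is $o(1)$ in $Y$. The left end is
symmetric.

Bounded linear maps are weakly continuous. On bounded sets so are the products and quotients
used above, by the compact embeddings into $C^0$. The corrections $h$ are weakly continuous
because they are the unique fixed points in closed balls.
\end{proof}

By Proposition~\ref{iso} and Lemma~\ref{close} there are closed balls $\mathbb B_k$ around
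$U_*$, with radii tending to $0$, which are mapped into themselves by
\begin{equation}\label{newton}
U\mapsto U-D\cF(U_*)^{-1}\cF_k(U;b,\rho,s)
\end{equation}
for all parameters in \eqref{range}.

Suppose that $\cF_k=0$. On a cell $X$ between the levels $j$ and $j+1$ we define $\phi$ by
letting $R_X\phi$ be $\fa^jf$ on the left collar, $\fa^{j+1}v$ on the neck, and $\fa^{j+1}f$
on the right collar. Since $\fa$ commutes with rotations, $\phi:M\to\mathbb S^2$ is
continuous. If moreover $\kappa=0$, then $\cH_\phi=k^2e^{-k}\tilde q$ on every piece.
Lemma~\ref{noether}(b) applies along the circles, to $f$ and $v$ along right ends, and to
$-1/f$ and $\bar v$ along left ends. In each case the $\bar z$-derivatives are exponentially
smaller than the $z$-derivatives. We conclude:
\begin{equation}\label{glued}
\text{if $\cF_k=0$ and $\kappa=0$, then $\phi$ is harmonic on $M\setminus c_0$,
and on $M$ if also $\mu=\rho=0$.}
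\end{equation}

\section{Development of the periods}\label{periods}

In this section $U\in\mathbb B_k$ solves $\cF_k=0$. In particular $\mu=o(1)$. For a circle $c$ put
$$\Pi_c=k^{-1}e^k\oint_c\Theta_{f^l},\qquad\Xi_c=k^{-1}e^k\oint_c\Theta_{f^r}.$$
By \eqref{C2} these vectors are bounded, and $\Pi_c^1=ie_c+o(1)$.

\begin{lem}\label{cell}
For every cell $X$,
$$\sum_{l(c)=X}\Pi^1_c=\sum_{r(c)=X}\Xi^1_c+o(\theta^2),\qquad
\kappa_X=\sum_{r(c)=X}\Xi^2_c+\sum_{l(c)=X}\ol{\Pi^0_c}+o(\theta^2).$$
\end{lem}

\begin{proof}
The main term of \eqref{C2} is holomorphic. So the sums can be replaced by integrals over the
ends of the neck, with error $O^*(e^{-k/2})$. On the right end $f=v$, whence
$f_z-f_{\bar z}=v_z-v_{\bar z}$. Up to factors $1+O^*(e^{-k/2})$ we get $f=F$ and
$f_z=\alpha$ there. The first two matching conditions and \eqref{N1} give
$\cH_f=\alpha\beta$ with the same accuracy. Hence $\Theta^0_f=\beta\,dz$ and
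$\Theta^1_f=F\beta\,dz$, up to $O^*(e^{-5k/4})$.

On the left end the same argument applies to $-1/f=\bar v$. As
$\Theta_{-1/f}=(\Theta_f^2,-\Theta_f^1,\Theta_f^0)$, it gives $\Theta^2_f=\alpha\,dz$ and
$\Theta^1_f=-G\alpha\,dz$, up to $O^*(e^{-5k/4})$. Finally $F$ and $G$ have mean $0$, so
$\oint F\beta\,dz=\oint F\,dG=-\oint G\,dF=-\oint G\alpha\,dz$.
\end{proof}

\begin{lem}\label{saddle}
There are constants $S_c$ and $T_c$, independent of $k$ and of the parameters, with
$$\Pi^2_c=\theta e^sS_c+o(\theta),\qquad\ol{\Xi^0_c}=\theta e^{-s}T_c+o(\theta).$$
The $S_c$ take opposite nonzero values on the legs of the zero at level $-\delta$, and vanish
on all other circles. The same holds for the $T_c$ and the zero at level $\delta$.
\end{lem}

\begin{proof}
Up to $O^*(e^{-k/2})$ we have $\Pi_c^2=\oint_cEa_1^2w$, an integral in a right collar, where
$|E|\leq Ce^{k(x-1)}$. Let $p$ be the zero at level $-\delta$. If $c$ is not a leg of $p$, we
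can move it to a level $x<1-\delta$, and the integral is $o(\theta)$.

A leg of $p$ is homotopic to one loop of the figure eight through $p$. Near $p$ write
$z=z(p)+\xi^2$. The loop runs along the two rays bounding one of the sectors $\Re\xi^2>0$.
Pushing it to the left, we obtain a contour which passes through $p$ along a segment of the
imaginary axis, and otherwise stays in a compact subset of $\{x<1-\delta\}$. On the segment
$E=(1+o(1))e^{s-k\delta+iky(p)}e^{k\xi^2}$. The form $a_1^2w$ converges uniformly to
$A_*\eta$, which is nonzero at $p$ because $z_i\neq p_i$. The Gaussian integral gives
$\theta e^s(S_c+o(1))$ with $S_c\neq0$. The sum over the two legs is an integral over the end
of the neck, hence $O(e^{-k/4})$. The proof for $\Xi^0_c$ is symmetric.
\end{proof}

We define functions on the cells by $S_X=\sum_{r(c)=X}S_c$ and $T_X=\sum_{l(c)=X}T_c$. They
have sum $0$. They are nonzero, because the two legs of a zero lead to different cells. Put
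$$\mathcal A(b,\rho)=2i\cL b+i\ell_0\bar\rho\,\mathbf 1_{l(c_0)} .$$
By Lemma~\ref{laplace}, this is a real-linear isomorphism onto the space of all complex
functions on the cells.

\begin{prop}\label{obstruction}
We have
\begin{equation}\label{kappa}
\kappa=\mathcal A(b,\rho)+\theta(e^sS+e^{-s}T)+o(\theta).
\end{equation}
If $\kappa=0$, then $|\rho|+|\Im\mu|\leq o(1)\,|\Re\mu|$ and
\begin{equation}\label{mu}
2\ell_0\,\mu=\theta^2\Big(e^{-2s}\langle\cL^{-1}T,T\rangle
-e^{2s}\langle\cL^{-1}S,S\rangle\Big)+o(\theta^2).
\end{equation}
\end{prop}

\begin{proof}
On a circle $c$ put $R=R_{r(c)}R_{l(c)}^{-1}$ and $\tilde f=R^{-1}f^r$. Write
$k^{-1}e^k\oint_c\Theta_{\tilde f}=\hat\Pi_c=\Pi_c+\Delta_c$. By \eqref{jumpW},
$\Delta_c=0$ for $c\neq c_0$. On $c_0$ the Hopf differential jumps by
$k^2e^{-k}(\mu+\rho EA_*)\om^2$. Both $f^l$ and $\tilde f_z/k$ equal $EA_*(1+o(1))$ there,
and $f^l_{\bar z}=o(1)$. By the Riemann--Lebesgue lemma $\oint(EA_*)^j\om\to0$ for $j\neq0$.
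So \eqref{jumpW} gives
\begin{equation}\label{Delta}
\Delta_{c_0}=i\ell_0\,(\rho,\mu,0)+o(1)(|\mu|+|\rho|).
\end{equation}

The matrix $R\in\mathrm{SU}(2)$ has first row $(1,d_c)+O(\theta^2)$. It acts on $\Theta$ as on
$(\psi_2^2,\psi_1\psi_2,\psi_1^2)$. Hence
\begin{equation}\label{rot}
\Xi^0_c=\hat\Pi^0_c-2\bar d_c\hat\Pi^1_c+O(\theta^2),\qquad
\Xi^2_c=\hat\Pi^2_c+2d_c\hat\Pi^1_c+O(\theta^2).
\end{equation}
By Lemma~\ref{saddle}, $\hat\Pi_c^0$ and $\hat\Pi_c^2$ tend to $0$. The middle component is
therefore
\begin{align*}
\Xi^1_c&=(1-2|d_c|^2)\hat\Pi^1_c+d_c\hat\Pi^0_c-\bar d_c\hat\Pi^2_c+o(\theta^2)\\
&=\hat\Pi^1_c+d_c\,\Xi^0_c-\bar d_c\hat\Pi^2_c+o(\theta^2).
\end{align*}
We sum over $c$. Lemma~\ref{cell} gives $\sum(\Xi^1_c-\Pi^1_c)=o(\theta^2)$. The legs of a
splitting zero have the same left cell, and those of a merging zero have the same right cell.
Hence $\sum\bar d_cS_c=\langle S,b\rangle$ and $\sum d_c\ol{T_c}=-\langle b,T\rangle$. We obtain
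\begin{equation}\label{mu0}
i\ell_0\,\mu=\theta\big(e^s\langle S,b\rangle+e^{-s}\langle b,T\rangle\big)
+o(\theta^2+|\mu|+|\rho|).
\end{equation}
In particular $\mu=o(\theta)$. Now \eqref{Delta} and \eqref{rot} yield
$$\Xi^2_c=\theta e^sS_c+2ie_cd_c+o(\theta),\qquad
\ol{\Pi^0_c}=\theta e^{-s}T_c-2i\bar e_cd_c-\ol{\Delta^0_c}+o(\theta).$$
Together with Lemma~\ref{cell} this proves \eqref{kappa}.

Let $\kappa=0$. By \eqref{glued}, the map $R_{l(c_0)}\phi$ is harmonic on $M$ cut along $c_0$.
It equals $f^l$ and $\tilde f$ on the two sides of the cut. Lemma~\ref{noether}(a) and Stokes'
theorem give the exact identities $\Re\Delta^1_{c_0}=0$ and
$\Delta^0_{c_0}=\ol{\Delta^2_{c_0}}$. By \eqref{Delta} this implies
$|\rho|+|\Im\mu|\leq o(1)|\Re\mu|$. Then \eqref{kappa} gives
$$b=\tfrac i2\,\theta\,\cL^{-1}(e^sS+e^{-s}T)+o(\theta).$$
We insert this in \eqref{mu0}. The mixed terms cancel because $\cL$ is Hermitian, and
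\eqref{mu} follows.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

\subsection{Existence}
The two scalar products in \eqref{mu} are positive. Choose $s_0$ so that the bracket in
\eqref{mu} is positive at $-s_0$ and negative at $s_0$. Then choose $C_0$ so that
$|\mathcal A^{-1}(e^sS+e^{-s}T)|\leq C_0/2$ for $|s|\leq s_0$.

Consider the product of $\mathbb B_k$ with the ball and the interval in \eqref{range}. It is
convex, and compact and metrizable for the weak topology. We map it into itself by
\eqref{newton} together with
$$(b,\rho)\mapsto\operatorname{pr}\big((b,\rho)-\mathcal A^{-1}\kappa\big),\qquad
s\mapsto\operatorname{pr}(s+\Re\mu),$$
where $\operatorname{pr}$ denotes the nearest point projections. By Lemma~\ref{close} and the
Schauder--Tychonoff theorem, there is a fixed point for every large $k$.

At this point $\cF_k=0$, so Proposition~\ref{obstruction} applies. By \eqref{kappa},
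$(b,\rho)-\mathcal A^{-1}\kappa$ lies in the interior of the ball. Hence $\kappa=0$. By
\eqref{mu}, $s$ cannot be an endpoint of its interval. Hence $\Re\mu=0$, and therefore
$\mu=\rho=0$. By \eqref{glued}, $\phi$ is a smooth harmonic map on $M$.

The form $\Theta_\phi$ has no zeros. On the even collars this follows from Lemma~\ref{spinor},
because $\psi$ and $w$ have no zeros. On the other pieces
$\cH_\phi=k^2e^{-k}(\om\eta+o(1))$ has no zeros, so $\bar\pa\phi$ has none. By
Section~\ref{harm}, $(M,g_\phi,\sigma_\phi)$ carries an eigenspinor of length $1$ with
eigenvalue $2$.

\subsection{The spin structure}
The chains with boundary $\sum\epsilon_ip_i(\om_0)$ fall into $2^{2\gamma}$ classes modulo
boundaries and $2H_1(M;\Z)$. We carry out the construction for one chain $\fc_0$ in each class,
with the same $\om$ and $k$. We claim that the resulting spin structures are pairwise
different. Since $M$ has $2^{2\gamma}$ spin structures, $\sigma$ is then among them.

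Let $M'$ be the complement of fixed small discs around the zeros of $\om_0$. We may assume
that $t$ was chosen so large that $\eta/\om$ is close to $1$ on $M'$. Let $\ell$ be a loop in
$M'$ transverse to the boundaries of the pieces. Along $\ell$ write
$\Theta_\phi=(\psi_2^2,\psi_1\psi_2,\psi_1^2)\,\om$ with $\psi$ continuous. After one turn,
$\psi$ is multiplied by a sign. This sign is the monodromy of a square root of $\om$ in the
spin bundle, so it depends only on $\ell$ and $\sigma_\phi$.

Write $u\approx u'$ if $u/u'$ has small argument, and read $E$ as $E_\pm$ on the necks. On
$X\cap M'$ we have
$$\Theta^0_{R_X\phi}\approx\frac{\om}{EA_*}\quad\text{if the right circles of $X$ are even},
\qquad\Theta^2_{R_X\phi}\approx EA_*\om\quad\text{if they are odd}.$$
On even collars this is \eqref{C2}. On necks it follows from $\ol{v_{\bar z}}\approx\beta$ and
$v_z\approx\alpha$. On odd collars it follows from $\pa f\approx f\om$. Here we have used
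$$\Theta_{\fa f}=(\bar f^2,-\bar f,1)\,\frac{\pa f}{(1+|f|^2)^2}.$$
The argument of $EA_*$ has only small jumps, so $EA_*$ has a winding number along $\ell$, and
we can continue a square root of it. On the two kinds of cells we get
$(R_X\psi)_2\approx\pm(EA_*)^{-1/2}$ and $(R_X\psi)_1\approx\pm(EA_*)^{1/2}$ respectively.
On the circles $|\psi_1|$ and $|\psi_2|$ are comparable, so $R_X=1+o(1)$ can be ignored there.
We have $\psi_1/\psi_2=\phi\approx EA_*$ on even circles and $\phi\approx-EA_*$ on odd circles.
Thus the sign $\pm$ changes exactly at the odd circles. The monodromy of $\psi$ is therefore
$(-1)^{n_1+n_2}$, where $n_1$ is the number of crossings of odd circles and $n_2$ is the
winding number of $EA_*$.

Only the winding number of $A_*=A_0e^\chi$ depends on $\fc_0$. It equals that of $A_0$, since
$\chi$ is single valued with small jumps. By \eqref{weak}, it is the intersection number of
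$\ell$ and $\fc_0$, up to sign. Two of our chains differ by a cycle which is nonzero modulo $2$,
and some loop in $M'$ has odd intersection number with this cycle. This proves the claim.

\subsection{The area measure}
For each $k$ we take the solution with $\sigma_\phi=\sigma$. By \eqref{metric}, the necks and
the even collars have exponentially small area for $g_\phi$. On the two collars adjacent to
an odd circle, let $x'$ be the primitive of $dx$ which vanishes on the circle. By \eqref{C3},
$$dv_{g_\phi}=(1+o(1))\,\frac{k^2|f|^2}{(1+|f|^2)^2}\,dx\,dy,\qquad
|f|=(1+o(1))\,e^{s+kx'}|A_*| .$$
Since $A_*$ is continuous across the circle and $\int_\R e^{2u}(1+e^{2u})^{-2}du=\frac12$,
the measure $\frac2k\,dv_{g_\phi}$ converges weakly to $dy$ on the level set $\{x=1\}$ of
$x:M\to\R/2\Z$. This measure has mass $t^2/2$. In particular the area tends to infinity. After
rescaling to area $1$, the eigenvalue is $2\operatorname{Area}(M,g_\phi)^{1/2}\to\infty$.

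Finally, let $u$ be a smooth function on $M$. By Stokes' theorem, the integrals of $u\,dy$ over
any two level sets differ by at most $\int_M|du\wedge dy|=O(t)$. Their mean is
$\frac12\int_Mu\,dx\wedge dy$. Hence
$$\frac2{t^2}\int_{\{x=1\}}u\,dy\longrightarrow\int_Mu\,\frac i2\om_0\wedge\bar\om_0$$
along the sequence of Proposition~\ref{choice}. We choose $k$ sufficiently large for each
member of this sequence. This gives the metrics $g_j$ and proves Theorem~\ref{main}.\qed

\begin{thebibliography}{AGHM08}

\bibitem[Am09]{Am} B.~Ammann, The smallest Dirac eigenvalue in a spin-conformal class and cmc
immersions, \emph{Comm. Anal. Geom.} \textbf{17} (2009), 429--479.

\bibitem[AGHM08]{AGHM} B.~Ammann, J.-F.~Grosjean, E.~Humbert and B.~Morel, A spinorial analogue
of Aubin's inequality, \emph{Math. Z.} \textbf{260} (2008), 127--151.

\bibitem[AHM06]{AHM} B.~Ammann, E.~Humbert and B.~Morel, Mass endomorphism and spinorial Yamabe
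type problems on conformally flat manifolds, \emph{Comm. Anal. Geom.} \textbf{14} (2006), 163--182.

\bibitem[ACGH85]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris,
\emph{Geometry of Algebraic Curves I}, Springer, 1985.

\bibitem[AP05]{AP} M.~Artebani and G.~P.~Pirola, Algebraic functions with even monodromy,
\emph{Proc. Amer. Math. Soc.} \textbf{133} (2005), 331--341.

\bibitem[EW76]{EW} J.~Eells and J.~C.~Wood, Restrictions on harmonic maps of surfaces,
\emph{Topology} \textbf{15} (1976), 263--266.

\bibitem[For02]{Fo} G.~Forni, Deviation of ergodic averages for area-preserving flows on surfaces
of higher genus, \emph{Ann. of Math.} \textbf{155} (2002), 1--103.

\bibitem[For81]{Fs} O.~Forster, \emph{Lectures on Riemann Surfaces}, Springer, 1981.

\bibitem[Fri98]{Fr} T.~Friedrich, On the spinor representation of surfaces in Euclidean 3-space,
\emph{J. Geom. Phys.} \textbf{28} (1998), 143--157.

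\bibitem[Kap90]{Ka} N.~Kapouleas, Complete constant mean curvature surfaces in Euclidean
three-space, \emph{Ann. of Math.} \textbf{131} (1990), 239--330.

\bibitem[KMP23]{KMP} M.~Karpukhin, A.~M\'etras and I.~Polterovich, Dirac eigenvalue optimisation
and harmonic maps to complex projective spaces, arXiv:2308.07875.

\bibitem[KKS89]{KKS} N.~Korevaar, R.~Kusner and B.~Solomon, The structure of complete embedded
surfaces with constant mean curvature, \emph{J. Differential Geom.} \textbf{30} (1989), 465--503.

\bibitem[Law70]{La} H.~B.~Lawson, Complete minimal surfaces in $S^3$,
\emph{Ann. of Math.} \textbf{92} (1970), 335--374.

\bibitem[Lem78]{Le} L.~Lemaire, Harmonic nonholomorphic maps from a surface to a sphere,
\emph{Proc. Amer. Math. Soc.} \textbf{71} (1978), 299--304.

\bibitem[Mar26]{Ma} P.~Martynyuk, Conformally critical metrics and optimal bounds for Dirac
eigenvalues on spin surfaces, arXiv:2604.14840.

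\bibitem[MP01]{MP} R.~Mazzeo and F.~Pacard, Constant mean curvature surfaces with Delaunay ends,
\emph{Comm. Anal. Geom.} \textbf{9} (2001), 169--237.

\end{thebibliography}
\end{document}
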